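\documentclass[11pt]{article}
\usepackage{amsthm,amsmath,amssymb,fullpage}
\newtheorem{thm}{Theorem}
\newtheorem{lm}{Lemma}
\newtheorem*{rem}{Remarks}
\newtheorem{claim}{Claim}

\begin{document}
\title{Diamond colorings and embeddings of cube complexes\\ in products of trees}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A diamond coloring of a graph is an edge coloring in which every cycle of
length four alternates between two colors. Every subgraph of a product of $m$
trees has such a coloring with $m$ colors. We construct a nonpositively curved
complex with one vertex and twelve squares whose universal cover has no diamond
coloring with finitely many colors. Thus a CAT(0) cube complex with a proper
cocompact group action need not embed in a finite product of trees, even in
dimension two. It need not even have a quasi-median coarse embedding in a finite
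product of hyperbolic spaces.

The same argument shows that the nice labeling conjecture of Rozoy and
Thiagarajan fails for regular event structures. It also fails for event
structures of degree three, the least degree possible.
\end{abstract}

\section{Introduction}

The universal cover of a finite graph is a tree. The analogues of trees in
higher dimensions are the CAT(0) cube complexes, and the simplest of these are
the finite products of trees. Haglund, Niblo, Sageev and Chepoi each asked
whether every CAT(0) cube complex of bounded degree embeds isometrically in such
a product; see \cite{ch}. Embeddings here are understood at the level of
1-skeleta, with the graph metric.

This is a question about edge colorings. Following Manin \cite{manin}, we call a
cycle of length four a \emph{diamond}. An edge coloring is a \emph{diamond
coloring} if, in every diamond, opposite edges have the same color and adjacent
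edges have different colors. A \emph{hyperplane} of a cube complex is a class of
edges under the equivalence relation generated by being opposite in a square. A
diamond coloring of a CAT(0) cube complex is therefore a coloring of its
hyperplanes in which crossing hyperplanes receive different colors.

A closely related problem arose in the theory of concurrency. Rozoy and
Thiagarajan \cite{rt} conjectured that every event structure of finite degree
has a \emph{nice labeling} with finitely many labels; the definitions are in
Section 4. This is true in degree two \cite{abcr}, and Santocanale \cite{santo}
proved it for tree-like structures of degree three. Chepoi \cite{chepoi} gave a
counterexample of degree five, using Burling's triangle-free graphs of large
chromatic number \cite{burling}.

Chepoi and Hagen \cite{ch} turned this example into a five-dimensional complex
of bounded degree which embeds in no finite product of trees. Their paper also
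claimed a positive answer in dimension two, but a later correction restricts
that claim to complexes with no 5-cycle in any vertex link. We also recall a
recent construction by Davies and Petyt of two-dimensional counterexamples based
on Burling graphs. We have not been able to consult it, and our result on degree
three may overlap with it.

To our knowledge, none of these examples has a cocompact group action, and the
question has remained open in the case relevant to group theory: \emph{does the
universal cover of a compact nonpositively curved cube complex embed in a finite
product of trees?} The answer is yes if the fundamental group is hyperbolic
\cite{haglund} or the complex is virtually special \cite{hw}. The negative
results we know of in this setting concern only colorings with symmetry. For
example, Chalopin and Chepoi \cite{cc} used a complex of Wise \cite{wise} to
build a regular event structure with no \emph{regular} nice labeling. This
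leaves open whether a regular event structure always has some finite nice
labeling.

We answer both questions in the negative. We first give an event structure of
degree three with no finite nice labeling, since it displays the combinatorial
part of the argument in isolation. We then prove the main result, that a certain
compact square complex has a universal cover with no finite diamond coloring.
The statement about regular event structures follows at once. Finally, we show
that the obstruction persists for maps which respect geodesics only up to a
bounded error.

\section{Methods}

Diamonds also play a part in the way in which Manin \cite{manin} controls nonrepetitive
edge colorings. His saturation lemma forces a diamond to have only two colors. A
dense block of diamonds is then rigid, and can be used to make distant parts of
a graph carry the same colors. He joins such blocks by a few thin connections,
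so that the graph is dense locally and sparse globally. In our problem the rule
for diamonds is given from the outset, and we use it to
transport and compare colors.

What we transport is the sequence of colors along a path, which we regard as a
stack. Suppose that we can always replace a top segment of the stack by a single
color which does not occur in that segment. Then infinitely many colors are
needed. This is Burling's argument, in essentially the on-line form of
\cite{kpw}.

Without symmetry, one can build a separate gadget for every stack and every
segment. A compact complex has only finitely many squares, and these must find
the beginning of a segment at any depth. We deal with this by separating the
\emph{labels} of the edges, which come from the compact complex, from their
\emph{colors}. Our dense block is a product of two trees. Moving a path across
it preserves the colors, but can rewrite the labels in any way we please. We may
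thus mark the chosen segment with one label and the rest of the stack with
another. Three further squares then perform the replacement.

\section{Preliminaries}

Trees may be infinite and may have vertices of any degree. Products of graphs
are Cartesian products.

\begin{lm}[Diamond lemma]
Every subgraph of a product of $m$ trees has a diamond coloring with $m$ colors.
\end{lm}
\begin{proof}
Color an edge by the coordinate in which its ends differ. A diamond projects to
a closed walk in each tree, so it uses each color an even number of times. It
cannot lie in a single tree, so it uses two colors, each twice. If two
consecutive edges had the same color, the second would undo the first, and two
vertices of the diamond would coincide.
\end{proof}

\begin{lm}[Stack lemma]
Let $\mathcal W$ be a set of finite words which contains the empty word. Suppose
that whenever $uv\in\mathcal W$, where $u$ and $v$ may be empty, there is a
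letter $\gamma$ not occurring in $v$ such that $u\gamma\in\mathcal W$. Then
infinitely many letters occur in $\mathcal W$.
\end{lm}
\begin{proof}
We show by induction on $m$ that for every $u\in\mathcal W$ there is a word $v$
with at least $m$ distinct letters such that $uv\in\mathcal W$. For $m=0$, take
the empty word.

Assume the statement for $m$. Applying it twice, we find words $v$ and $v'$,
each with at least $m$ distinct letters, such that $uv$ and $uvv'$ are in
$\mathcal W$. If $vv'$ has more than $m$ distinct letters, we are done.
Otherwise $v$ and $v'$ have the same set of $m$ letters. By hypothesis there is
a letter $\gamma$ outside this set with $uv\gamma\in\mathcal W$, and $v\gamma$
has $m+1$ distinct letters.
\end{proof}

We also use two standard facts. The \emph{link} of a vertex in a square complex
is the graph with a vertex for each end of an edge there, and an edge for each
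corner of a square.
\begin{enumerate}
\item[(F1)] If no link has a loop, a double edge or a triangle, then the complex
is nonpositively curved and its universal cover is CAT(0). In particular, every
square of the cover is bounded by a diamond \cite[Chapters II.4 and II.5]{bh}.
\item[(F2)] In a CAT(0) cube complex, adjacent sides of a square belong to
different hyperplanes. Each hyperplane is the set of edges between the two parts
of a partition of the vertices. The distance between two vertices in the
1-skeleton is the number of hyperplanes separating them \cite{sageev}.
\end{enumerate}

\section{Event structures of degree three}

An \emph{event structure} is a partially ordered set of events, each with
finitely many predecessors, together with a symmetric irreflexive relation
called \emph{conflict}. Conflict is inherited: if $e$ conflicts with $f$ and
$f\le f'$, then $e$ conflicts with $f'$. A \emph{configuration} is a finite set
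of events which is closed under predecessors and contains no conflict. An event
$e\notin C$ is \emph{enabled} at $C$ if $C\cup\{e\}$ is a configuration.

The \emph{degree} is the largest number of events enabled at one configuration.
A labeling of the events is \emph{nice} if events enabled at the same
configuration always have different labels. The \emph{domain} is the directed
graph on the configurations with an edge from $C$ to $C\cup\{e\}$ whenever $e$
is enabled at $C$. Giving this edge the label of $e$ turns a nice labeling into
a diamond coloring of the domain.

\begin{thm}
There is an event structure of degree at most three which has no nice labeling
with finitely many labels.
\end{thm}
\begin{proof}
We build a rooted tree whose nodes are \emph{decisions} and \emph{forks}. Each
node carries a stack $e_1\dots e_n$ of \emph{stack events} and a pointer $j$
with $0\le j\le n$. The root is a decision with an empty stack.

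A decision has as a child a fork with the same stack and pointer. If $j<n$, it
has a second child, a decision with the same stack and pointer $j+1$. Each fork
creates a new stack event $e$. Its only child is a decision with stack
$e_1\dots e_je$ and pointer $0$.

The events are the stack events and the edges of the tree. The order is
generated by two rules:
\begin{itemize}
\item An edge precedes the edges farther from the root on the same branch.
\item The event created at a fork is preceded by the edge entering that fork,
and by $e_j$ if $j>0$.
\end{itemize}
Conflict is generated, under inheritance, by two further rules:
\begin{itemize}
\item The two edges leaving a decision are in conflict.
\item The edge leaving a fork conflicts with $e_{j+1}$ if $j<n$.
\end{itemize}

Every stack is a chain in this order, and an event removed from the stack never
returns to it on the same branch. It follows that the path from the root to a
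node, together with any initial segment of the stack at that node, is closed
under predecessors and contains no generating conflict. Every event lies in a
set of this kind. Hence conflict is irreflexive, and these sets are
configurations.

Now let $C$ be any configuration. Its edges form a path from the root to some
node $\nu$, and an enabled edge must leave $\nu$. An enabled stack event must
have been created on this path. It cannot have been removed from the stack on
the way to $\nu$, since it would then conflict with the edge at which it was
removed. So it belongs to the stack at $\nu$, or it is created at $\nu$. At most
one event of the stack is enabled, since the stack is a chain. Thus at a
decision at most two edges and one stack event are enabled, and at a fork at
most one edge and two stack events.

Finally, take a nice labeling. Let $\mathcal W$ be the set of label sequences of
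the stacks at decisions with pointer $0$. Suppose that such a stack
$e_1\dots e_n$ reads $uv$. Descend to the fork with this stack and with pointer
$j=|u|$, and let $\gamma$ be the label of its new event $e$. For $j<i\le n$, both
$e$ and $e_i$ are enabled at the configuration consisting of the path to the
fork and $e_1,\dots,e_{i-1}$. So $\gamma$ does not occur in $v$. The stack at the
child of the fork reads $u\gamma$, and the stack lemma applies.
\end{proof}

\section{Products of trees}

We now realize the operations on the stack inside the universal cover of a
single finite complex.

\begin{thm}
There is a nonpositively curved square complex $X$, with one vertex, eight edges
and twelve squares, such that the 1-skeleton $\Gamma$ of its universal cover has
no diamond coloring with finitely many colors. Consequently $\Gamma$ is not a
subgraph of any finite product of trees, and in particular has no isometric
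embedding in one.
\end{thm}
\begin{proof}
The edges of $X$ are directed loops
\[
a_0,\ a_1,\ a_2,\qquad x_0,\ x_1,\ x_2,\qquad k,\qquad t,
\]
with subscripts in the field $\mathbb F_3$. We draw each square with its
horizontal sides pointing right and its vertical sides pointing up. The squares
are as follows, where $p$ and $q$ range over $\mathbb F_3$.
\[
\begin{array}{l|cccc}
 & \text{bottom} & \text{left} & \text{top} & \text{right}\\ \hline
\text{nine transport squares} & a_p & x_q & a_{p+q} & x_{p-q}\\
\text{the comparison square} & a_1 & k & a_1 & k\\
\text{the first return square} & a_0 & t & a_0 & t\\
\text{the second return square} & k & t & a_1 & t
\end{array}
\]

\begin{claim}
The complex $X$ is nonpositively curved.
\end{claim}
\begin{proof}
Write $e^-$ and $e^+$ for the initial and terminal ends of a loop $e$. A square
with bottom $b$, left side $l$, top $u$ and right side $r$ contributes the edges
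$b^-l^-$, $b^+r^-$, $u^-l^+$ and $u^+r^+$ to the link. The four maps sending
$(p,q)$ to
\[
(p,q),\qquad (p,p-q),\qquad (p+q,q),\qquad (p+q,p-q)
\]
are bijections of $\mathbb F_3^2$. So the transport squares join each $a_p^\pm$
to each $x_q^\pm$ exactly once. The comparison square joins each of $a_1^\pm$ to
each of $k^\pm$ once. The return squares join $t^-$ to $a_0^\pm$ and $k^\pm$, and
$t^+$ to $a_0^\pm$ and $a_1^\pm$. Thus the link has no loops or double edges.

Without $t^-$ and $t^+$ the link is bipartite, with the $a_p^\pm$ on one side.
The neighbors of $t^-$ are pairwise nonadjacent, and so are those of $t^+$. Hence
there is no triangle, and (F1) applies.
\end{proof}

The edges of $\Gamma$ inherit directions and labels from $X$. Each vertex has
exactly one outgoing edge with each label, and is the bottom left corner of
exactly one lift of each square. We write $yw$ for the end of the directed path
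which starts at $y$ and reads $w$. Fix a vertex, and let $\Gamma^+$ be the
subgraph induced by the vertices reachable from it by directed paths. A square
lies in $\Gamma^+$ whenever its bottom left corner does. All paths in the rest
of the proof are directed paths in $\Gamma^+$.

Two paths $g_0\dots g_n$ and $h_0\dots h_n$ \emph{bound a strip} if
$g_ig_{i+1}h_{i+1}h_i$ bounds a square for every $i<n$. Two paths are
\emph{parallel} if they are connected by a finite sequence of strips.
Corresponding subpaths of parallel paths are parallel. A \emph{track} is a path
whose labels all belong to $\{a_0,a_1,a_2\}$.

\begin{claim}
Given a track of length $n$ and any word of length $n$ in $a_0,a_1,a_2$, there
is a parallel track labeled by that word.
\end{claim}
\begin{proof}
Let the track read $a_{p_0}\dots a_{p_{n-1}}$, with $n\ge1$, and choose
$c\in\mathbb F_3$. We lay a row of transport squares on top of the track,
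beginning with the one whose left side is $x_c$. The left sides $x_{q_i}$ of
these squares satisfy
\[
q_0=c,\qquad q_{i+1}=p_i-q_i,
\]
and the top of the row is a parallel track with subscripts $p_i+q_i$.

In the ring $\mathbb F_3[z]/(z^n)$, put $P=\sum p_iz^i$ and $Q=\sum q_iz^i$. Then
$Q=c+z(P-Q)$, so the new track is described by
\[
P+Q=\lambda P+\frac{c}{1+z},\qquad\text{where}\quad \lambda=1+\frac{z}{1+z}.
\]
After $n$ rows, with choices $c_1,\dots,c_n$, we reach a parallel track described
by
\[
\lambda^nP+\frac1{1+z}\sum_{j=1}^n c_j\lambda^{n-j}.
\]
For $0\le j<n$, the lowest term of $(\lambda-1)^j$ is $z^j$. These elements
therefore form a basis of the ring over $\mathbb F_3$, and hence so do
$1,\lambda,\dots,\lambda^{n-1}$. Since $1+z$ is a unit, a suitable choice of the
$c_j$ gives any element of the ring.
\end{proof}

For use in the next section, we prove the last step for paths of any fixed
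length $R\ge1$. An \emph{$R$-block} is a path of length $R$ which is either a
track or is labeled $k^R$. A coloring of the $R$-blocks is \emph{admissible} if
\begin{enumerate}
\item[(1)] parallel blocks have the same color, and
\item[(2)] the blocks labeled $a_1^R$ and $k^R$ which start at the same vertex
have different colors.
\end{enumerate}

\begin{claim}
For every $R$, an admissible coloring uses infinitely many colors.
\end{claim}
\begin{proof}
A track whose length is a multiple of $R$ splits into consecutive blocks, and so
has a word of colors. Let $\mathcal W$ be the set of these words, including the
empty word. We check the hypothesis of the stack lemma.

Let $uv\in\mathcal W$. By Claim 2 and (1), the word $uv$ is carried by a track
labeled $a_0^{R|u|}a_1^{R|v|}$. Let $y$ be the vertex reached after the first
$R|u|$ edges, and let $\gamma$ be the color of the block labeled $k^R$ which
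starts at $y$.

The blocks labeled $k^R$ which start at $ya_1^i$ and at $ya_1^{i+1}$ bound a strip
of comparison squares. So all these blocks have color $\gamma$. Applying (2) at
the vertices $ya_1^{Rj}$ with $0\le j<|v|$, we see that $\gamma$ does not occur
in $v$.

Now follow the track as far as $y$ and continue along $k^R$. This path is labeled
$a_0^{R|u|}k^R$, and its blocks have colors $u\gamma$. Since all vertical sides of
the return squares are labeled $t$, we can lay a row of return squares on top of
it. The top of the row is a parallel track labeled $a_0^{R|u|}a_1^R$. Hence
$u\gamma\in\mathcal W$.
\end{proof}

A diamond coloring of $\Gamma$, or just of $\Gamma^+$, restricts to an admissible
coloring of the 1-blocks. By Claim 3 it uses infinitely many colors. The rest of
the theorem follows from the diamond lemma.
\end{proof}

\begin{rem}
The group $\pi_1(X)$ acts freely and transitively on the vertices of $\Gamma$,
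which is a Cayley graph of degree 16. Dimension two is the least possible. The
link contains the 5-cycle $x_0^-,a_1^-,k^-,t^-,a_0^-$, so the example is
consistent with the corrected theorem of Chepoi and Hagen.
\end{rem}

An event structure is \emph{regular} if it has finite degree and the futures of
its configurations fall into finitely many isomorphism types. Here the
\emph{future} of a configuration is the part of the domain reachable from it.

\begin{thm}
There is a regular event structure which has no nice labeling with finitely many
labels.
\end{thm}
\begin{proof}
We use the following result of Chalopin and Chepoi \cite{cc}. Suppose that the
edges of a finite nonpositively curved cube complex are directed so that opposite
sides of every square point the same way. Then the vertices of the universal
cover which are reachable from a given vertex induce the domain of a regular
event structure.

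This applies to $X$, and the domain is $\Gamma^+$. A nice labeling gives a diamond
coloring of $\Gamma^+$, which we have shown to need infinitely many colors.
\end{proof}

\section{Coarse embeddings}

One might hope to recover an embedding by allowing bounded errors and more
general factors. We say that a metric space is \emph{$\delta$-hyperbolic} if any
four of its points satisfy
\[
d(p,q')+d(p',q)\le\max\{d(p,q)+d(p',q'),\ d(p,p')+d(q,q')\}+\delta .
\]
Trees are 0-hyperbolic. A map $f$ from the vertices of $\Gamma$ to a metric space
is \emph{$C$-monotone} if
\[
d(f(p),f(q))+d(f(q),f(r))\le d(f(p),f(r))+C
\]
whenever $q$ lies on a shortest path from $p$ to $r$. A quasi-median map to a
geodesic hyperbolic space is $C$-monotone for some $C$, because it sends such a
$q$ to within a bounded distance of a geodesic from $f(p)$ to $f(r)$. The next
theorem therefore rules out quasi-median coarse embeddings of $\Gamma$ in finite
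products of such spaces.

\begin{thm}
Let $f_1,\dots,f_m$ be $C$-monotone maps from the vertices of $\Gamma$ to
$\delta$-hyperbolic spaces. For every $R\ge1$ there are vertices $p$ and $q$ at
distance $R$ such that $d(f_i(p),f_i(q))\le 3C+\delta$ for all $i$.
\end{thm}
\begin{proof}
Opposite sides of a square point the same way. By (F2), all edges of a hyperplane
therefore point from one of its sides to the other. A directed path thus crosses
no hyperplane twice, and the ends of an $R$-block are at distance $R$.

Take two parallel blocks, from $p$ to $q$ and from $p'$ to $q'$. They cross the
same hyperplanes in the same direction, so none of these hyperplanes separates
$p$ from $p'$ or $q$ from $q'$. By (F2), each point in the cyclic sequence
$p,q,q',p'$ lies on a shortest path between its two neighbors in the sequence.

Fix $i$. Let $A,A',B,B',U,V$ be the distances between the images under $f_i$ of
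the pairs $pq$, $p'q'$, $pp'$, $qq'$, $p'q$, $pq'$, respectively. Monotonicity
gives
\[
A+B\le U+C,\quad A'+B'\le U+C,\quad A+B'\le V+C,\quad A'+B\le V+C .
\]
The triangle inequality gives $U\le A'+B'$ and $V\le A'+B$. Adding the first and
third inequalities above, we get $A\le A'+C$. By symmetry,
\begin{equation}\label{opp}
|A-A'|\le C .
\end{equation}
Adding all four and using hyperbolicity, we get
\[
A+A'+B+B'\le U+V+2C\le\max\{A+A',\,B+B'\}+2C+\delta ,
\]
and hence
\begin{equation}\label{adj}
\min\{A,B\}\le 2C+\delta .
\end{equation}

Suppose that the theorem fails for some $R$. From each class of parallel
$R$-blocks choose one block, and choose an index $i$ such that $f_i$ sends its
ends more than $3C+\delta$ apart. Give the whole class the color $i$. By
\eqref{opp}, the map $f_i$ sends the ends of every block of color $i$ more than
$2C+\delta$ apart.

For any vertex $y$ of $\Gamma^+$, the blocks labeled $a_1^R$ which start at $y$
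and at $yk^R$ are parallel. Apply \eqref{adj} to them, with $p=y$, $q=ya_1^R$ and
$p'=yk^R$. It shows that the blocks labeled $a_1^R$ and $k^R$ which start at $y$
cannot both have color $i$. We have obtained an admissible coloring with $m$
colors, contrary to Claim 3.
\end{proof}

The proof depends on monotonicity. It does not decide whether $\Gamma$ has an
arbitrary quasi-isometric embedding in a finite product of trees.

\section{Acknowledgements}

Besides the terminology of Manin and the ideas of Burling described above, we owe to Chepoi
\cite{chepoi} the use of Burling's construction for problems of this kind. Linear
rules over $\mathbb F_3$ like that of the transport squares appear in the
bireversible automaton of Bondarenko, D'Angeli and Rodaro \cite{bdr}. Attaching
extra cells to a quotient of a product of trees, in order to obtain a cocompact
counterexample, has precedents in the work of Chalopin and Chepoi \cite{cc} and
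of Shepherd \cite{shep}.

\end{document}
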